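\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\G{\mathcal G}
\def\HH{\mathcal H}
\def\CC{\mathcal C}
\def\bb{\mathbf b}
\def\fm{\mathfrak m}
\def\fc{\mathfrak c}
\let\eps=\varepsilon
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Almost sure rates of mixing for hyperbolic SRB measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random dynamical systems, SRB measures, Lyapunov exponents, decay of correlations.}
\subjclass[2020]{37H15, 37D25, 37A25}

\begin{abstract}
We show that the almost sure rate of mixing of any hyperbolic SRB measure of a random diffeomorphism is controlled by its finite-time Lyapunov exponents. After a finite decomposition of the measure, correlations at time $n$ are bounded by the measure of the orbits that have not become hyperbolic by time $n/2$, plus an exponentially small term. The dimension and the ergodic driving system are arbitrary, and no tower, dominated splitting or invariant volume is assumed. We deduce that, for i.i.d.\ diffeomorphisms with bounded transition densities, nonzero Lyapunov exponents alone give almost sure exponential mixing, up to that decomposition. This covers random H\'enon maps with a positive exponent.
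\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A chaotic system should forget its initial state as fast as its orbits become hyperbolic. The usual way to turn this principle into a theorem is to build a Young tower and estimate its tail \cite{Y98,Y99}. Random towers for noninvertible maps were developed in \cite{BBM,BBR}. Alves, Bahsoun and Ruziboev \cite{ABR} introduced them for diffeomorphisms, and \cite{ABRV} allows an ergodic driving system. The difficulty is the construction of the tower. In \cite{ABR} it is carried out, following \cite{AL}, for small perturbations of attractors that have a dominated splitting with a uniformly contracted bundle.

Without domination, almost sure mixing has been obtained from strong forms of randomness. One approach uses ergodic properties of the two-point motion \cite{DKK,BCZG}. Another assumes that \emph{every} vector or covector is expanded on average. It is due to DeWitt and Dolgopyat for conservative systems \cite{DD1,DD2}, and it has been extended to dissipative systems under an effective expansion condition \cite{BO,BOH}. For maps with diffusive noise all of whose exponents are positive, random towers are built in \cite{LTT}.

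In this paper we prove the principle for all hyperbolic SRB measures of random diffeomorphisms. The result is a single inequality, valid for exponential, stretched exponential and polynomial rates alike. We then estimate its right-hand side for absolutely continuous noise, with no geometric or irreducibility hypothesis. As far as we know, both results are new.

Let $M$ be a closed connected Riemannian manifold of dimension $d$, and let $0<\alpha\le1$. Let $\sigma$ be an invertible ergodic measure preserving map of a Lebesgue space $(\Omega,P)$. Let $\omega\mapsto f_\omega$ be a measurable family of diffeomorphisms of $M$ such that $f_\omega$ and $f_\omega^{-1}$ have uniformly bounded $C^{1+\alpha}$ norms, and fix $K>0$ with $\|Df_\omega^{\pm1}\|\le e^K$. Put
\[
f^n_\omega=f_{\sigma^{n-1}\omega}\circ\dots\circ f_\omega,\qquad F(\omega,x)=(\sigma\omega,f_\omega x).
\]
An $F$-invariant probability $\mu$ with marginal $P$ disintegrates into an equivariant family $\{\mu_\omega\}$. For a probability $\nu$ on the fibre over $\omega$ we write
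\[
\CC_n(\varphi,\psi,\nu)=\int(\varphi\circ f^n_\omega)\,\psi\,d\nu-\int\varphi\circ f^n_\omega\,d\nu\int\psi\,d\nu .
\]
The norm $\|\varphi\|_\eta$ is the sum of the supremum of $|\varphi|$ and its $\eta$-H\"older constant.

\subsection{Hyperbolicity times}
Let $\mu$ be ergodic, with Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. We call $\mu$ \emph{hyperbolic} if $\lambda_k>0>\lambda_{k+1}$ for some $1\le k<d$. Then almost every point has an unstable space $E^u$ of dimension $k$ and a local unstable manifold. The latter is a $C^{1+\alpha}$ disc, depending measurably on the point and tangent to $E^u$ at typical points, and any two of its points are backward asymptotic \cite{Ru,LQ}. We call $\mu$ an \emph{SRB measure} if its conditional measures on unstable manifolds are absolutely continuous.

Let $\G$ be the bundle of $k$-planes in $TM$. The maps $f_\omega$ act on $\G$, the map $F$ acts on $\Omega\times\G$, and we lift $\mu$ to $\Omega\times\G$ by means of $E^u$. For $z=(\omega,x,E)$ set
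\[
\fm_n(z)=\min_{v\in E,\,|v|=1}|Df^n_\omega(x)v|,\qquad
\fc_n(z)=\big\|Df^n_\omega(x):T_xM/E\to T_{f^n_\omega x}M/Df^n_\omega(x)E\big\|,
\]
and, for $\ell\ge1$ and $0<\chi\le K$,
\[
\Lambda(\ell,\chi)=\{z:\ \fm_\ell(z)\ge e^{\chi\ell},\ \fc_\ell(z)\le e^{-\chi\ell}\},\qquad \delta=10^{-6}\alpha^2(\chi/K)^3 .
\]
The pair $(\ell,\chi)$ is \emph{admissible} if $\mu(\Lambda(\ell,\chi))>1-\delta/2$. By the Oseledets theorem, this holds whenever $\chi<\min_i|\lambda_i|$ and $\ell$ is large. For an admissible pair we define the \emph{hyperbolicity time}
\[
\HH(z)=\min\big\{n\ge1:\ \#\{-m\le j<m: F^jz\notin\Lambda(\ell,\chi)\}\le\delta m\ \text{ for all }m\ge n\big\}.
\]
It is finite $\mu$-almost everywhere, by Birkhoff's theorem. It takes the place of the expansion time of \cite{AL,ABR}.

\subsection{Statements of abstract results}
The \emph{relative square} of $\mu$ is the measure $\int\delta_\omega\times\mu_\omega\times\mu_\omega\,dP$. It is invariant under $(\omega,x,y)\mapsto(\sigma\omega,f_\omega x,f_\omega y)$, and its ergodicity is the fibrewise form of weak mixing.

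\begin{theorem}\label{main}
Let $\mu$ be an ergodic hyperbolic SRB measure and let $(\ell,\chi)$ be admissible. There are $q\ge1$ and measurable families of mutually singular probabilities $\mu^1_\omega,\dots,\mu^q_\omega$, permuted by the dynamics, with $\mu_\omega=\frac1q\sum_i\mu^i_\omega$, for which the following holds. There are $C,c>0$ such that, for almost every $\omega$ and all $n\ge n_0(\omega)$,
\[
|\CC_n(\varphi,\psi,\mu^i_\omega)|\le 8\,\|\varphi\|_\infty\|\psi\|_\infty\;\mu^i_\omega\{\HH>n/2\}+Ce^{-c\eta n}\|\varphi\|_\eta\|\psi\|_\eta
\]
for all $i$, all $\eta\in(0,1]$ and all $\varphi,\psi\in C^\eta(M)$. One has $q=1$ if and only if the relative square of $\mu$ is ergodic.
\end{theorem}

The tail of $\HH$ can be bounded by large deviations. Let $J=\log|\det Df_\omega|_{E^u}|$, and for a bounded observable $\Phi$ put
\[
\mathcal D_n(\Phi,\epsilon)=\Big\{z:\ \Big|\frac1{2m}\sum_{j=-m}^{m-1}\Phi(F^jz)-\int\Phi\,d\mu\Big|>\epsilon\ \text{ for some }m\ge n\Big\}.
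\]

\begin{corollary}\label{ld}
Let $\mu$ be an ergodic hyperbolic SRB measure. There are $\epsilon>0$, $\ell\ge1$ and a bounded observable $\Xi(\omega,x)$, which is a continuous function of $Df^\ell_\omega(x)$, such that Theorem~\ref{main} holds with $\{\HH>n/2\}$ replaced by $\mathcal D_{n/2}(J,\epsilon)\cup\mathcal D_{n/2}(\Xi,\epsilon)$.
\end{corollary}

So exponential, stretched exponential or polynomial estimates for these two sets give decay of correlations of the same type, with no loss in the exponent in the last two cases.

For deterministic systems, large deviations were used to construct towers in \cite{AFLV} for expanding maps and in \cite{AM} for partially hyperbolic ones. When $\Omega$ is a point and the rate is exponential, Theorem~\ref{main} is close to the theory of strong positive recurrence of Buzzi, Crovisier and Sarig \cite{BCS}, which is applied to SRB measures in \cite{COSY}. We claim no priority for that case. Their theory rests on a symbolic coding of a single diffeomorphism, and we use no coding.

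\begin{remark}
Since $\sigma$ is only assumed to be ergodic, we obtain no estimate on the distribution of $n_0(\omega)$, whereas \cite{ABR} does estimate its random constants. Also, $\HH$ asks for hyperbolicity at most times, not only on average. Thus Theorem~\ref{main} does not formally contain the results of \cite{ABR}.
\end{remark}

\subsection{Applications}
Let ${\bf p}$ be a compactly supported probability on $\mathrm{Diff}^2(M)$. Let $P={\bf p}^{\mathbb Z}$, let $\sigma$ be the shift, and let $f_\omega=\omega_0$. An ergodic stationary measure $\nu$ has \emph{sample measures} $\mu_\omega=\lim_n(f^n_{\sigma^{-n}\omega})_*\nu$, and they define an ergodic measure $\mu$ \cite{LQ}. We say that $\nu$ has \emph{bounded transition densities} if, for some $n_*$ and $C$, the law of $f_\omega^{n_*}(x)$ has a density bounded by $C$ for $\nu$-almost every $x$.

\begin{theorem}\label{noise}
Let $\nu$ be an ergodic stationary measure with bounded transition densities, and assume that $\lambda_k>0>\lambda_{k+1}$ for some $k$. Then the sample measures have a finite decomposition as in Theorem~\ref{main}, and there is $c>0$ such that, for almost every $\omega$ and some $C_\omega$,
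\[
|\CC_n(\varphi,\psi,\mu^i_\omega)|\le C_\omega e^{-c\eta n}\|\varphi\|_\eta\|\psi\|_\eta\qquad\text{for all } n,\ i,\ \eta,\ \varphi,\ \psi .
\]
\end{theorem}

Ledrappier and Young \cite{LY} proved that these sample measures are SRB measures, and Theorem~\ref{noise} gives their rate of mixing. It applies, for instance, to any $C^2$ diffeomorphism of a torus with any additive noise of bounded density, provided that the exponents are as stated. The noise need not move tangent directions at all. Zero exponents must be excluded: the product of an Anosov map with the identity of the circle, with additive noise, preserves differences of the circle coordinates.

\begin{corollary}\label{henon}
Compose the H\'enon maps $f_t(x,y)=(a+t-x^2+y,\,bx)$, where $a\in\RR$ and $0<|b|\le1$, with i.i.d.\ parameters $t$ having a bounded density with compact support. Then every compactly supported ergodic stationary measure with $\lambda_1>0$ satisfies the conclusion of Theorem~\ref{noise}.
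\end{corollary}

The proof of Theorem~\ref{main} couples pieces of unstable manifolds, as in \cite{Y99,D00,DD1}, and controls their size and curvature along orbits, as in \cite{CDP}. Such arguments normally need a recovery estimate for every piece left over by a failed attempt, and our hypothesis gives no estimate on individual pieces. We avoid this need. A coupling does not change the law of either of the two orbits, so each of them remains $\mu$-typical. We charge all the time lost in the coupling either to non-hyperbolic stretches of these two orbits or to cutting errors that have exponential moments. The tail of $\HH$ is then used only for the whole orbit, and never conditionally.

\section{Standard plaques}\label{s.plaques}

We fix an ergodic hyperbolic SRB measure $\mu$ and an admissible pair $(\ell,\chi)$. We embed $M$ isometrically in some $\RR^{\bar d}$ and give $\G$ the induced distance. In this section $C$, $c$ and $C_0\ge1$ depend only on $\alpha$ and $\bar d$. The constant $C_0$ is that of Lemma~\ref{step}.

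\subsection{Tempered points}
Choose a multiple $N$ of $\ell$ and set
\[
\gamma=\frac{\chi N}2,\qquad\Gamma=\frac{KN}\alpha,\qquad\vartheta=\frac\gamma\Gamma\le\frac12,\qquad\theta=\frac\vartheta{20},\qquad\beta=\frac{\vartheta^2}{4000}.
\]
We take $N$ so large that
\begin{equation}\label{N}
N\ge 8K\ell/\chi\qquad\text{and}\qquad\alpha\gamma\ge10^4C_0 .
\end{equation}
From now on time is counted in blocks of length $N$. We write $g^t=f^{tN}_\omega$ and $z_t=F^{tN}z$, and an object ``at time $t$'' lives in the fibre over $\sigma^{tN}\omega$. Constants $C_N$ may depend on $N$, on $M$ and on the bounds for the maps.

Let $\bb(z)=0$ if $\fm_N(z)\ge e^\gamma$ and $\fc_N(z)\le e^{-\gamma}$, and let $\bb(z)=1$ otherwise. Define the sets of forward and backward \emph{tempered} points
\[
T^+=\Big\{z:\sum_{t=0}^{m-1}\bb(z_t)\le\theta m\ \ \forall m\ge1\Big\},\qquad
T^-=\Big\{z:\sum_{t=-m}^{-1}\bb(z_t)\le\theta m\ \ \forall m\ge1\Big\}.
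\]

\begin{lemma}\label{count}
\begin{enumerate}
\item If $\HH(z)\le nN$, then $\sum_{t=-m}^{m-1}\bb(z_t)\le\beta m$ for all $m\ge n$, and $z_t\notin T^+$ for at most $n/200$ times $t\in[0,n)$.
\item Every $F^N$-invariant set of positive measure meets $T^+\cap T^-$ in a set of positive measure.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa=\chi/(8K)$. Suppose that at most $\kappa N$ of the points $F^jz$, $0\le j<N$, lie outside $\Lambda(\ell,\chi)$. Some residue class modulo $\ell$ contains at most $\kappa N/\ell$ of these times. Cut $[0,N)$ along that class. Since $\fm$ is supermultiplicative,
\[
\log\fm_N(z)\ge\chi N-2\kappa KN-2K\ell\ge\gamma .
\]
The same bound holds for $-\log\fc_N(z)$, so $\bb(z)=0$. As $\delta/\kappa\le\beta$, this proves the first assertion of (1).

The second is the covering argument behind the lemma of Pliss. Every $t$ with $z_t\notin T^+$ starts an interval on which $\bb$ has average greater than $\theta$. Choosing from left to right, cover all such $t\in[0,n)$ by disjoint intervals of this kind, of total length $X$. They lie in $[0,n+X)$, so $\theta X\le\beta(n+X)$. Since $\beta/\theta\le1/400$, we get $X\le n/200$.

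For (2), let $Y$ be the invariant set. By (1) and Birkhoff's theorem, $\int_Y\bb\,d\mu\le\beta\mu(Y)$. The maximal ergodic inequality gives $\mu(Y\setminus T^\pm)\le(\beta/\theta)\mu(Y)<\mu(Y)/2$.
\end{proof}

\subsection{Plaques and their images}
We use constants $\eps,r_*,\zeta_*\in(0,1/2)$. They are chosen in this order after $N$, each sufficiently small in terms of the previous ones.

A \emph{plaque} is a graph $S=\{\iota(u):u\in Q\}\subset M$ with $\iota(u)=u+h(u)$. Here $Q$ is a closed cube of side $r\le r_*$ in a $k$-dimensional subspace $E\subset\RR^{\bar d}$, and $h:Q\to E^\perp$ satisfies
\[
\|Dh\|\le1,\qquad [Dh]_\alpha\le\eps r^{-\alpha},
\]
where $[\,\cdot\,]_\alpha$ is the H\"older constant. The cube is part of the data, and the graph over a subcube is again a plaque. Attaching tangent planes, we view $S$ as a subset of $\G$. We also write $S$ for the probability on $\G$ that is the image of normalised Lebesgue measure on $Q$.

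The \emph{size} of $S$ is $r$ and its \emph{depth} is $W(S)=\log(r_*/r)$. Its \emph{centre} is the point over the centre of $Q$. The \emph{margin} of the point over $u$ is $\dist(u,\partial Q)$.

A family of at most three plaques $S^i$ is \emph{matched at level} $Z\ge0$ if they are graphs over the same cube and
\[
\sup|h^i-h^1|\le\zeta r,\qquad \zeta=\zeta_*e^{-Z}.
\]
A single plaque is such a family. In a given fibre, the value $b=1$ is always \emph{allowed} for the family, and $b=0$ is allowed if some member contains a point with $\bb=0$. Given an allowed $b$, and a small constant $c$, put
\[
(\lambda,r')=\big(e^\gamma,\ \min\{r_*,ce^\gamma r\}\big)\ \text{ if }b=0,\qquad
(\lambda,r')=\big(e^{-KN},\ ce^{-3\Gamma}r\big)\ \text{ if }b=1 .
\]
In both cases
\begin{equation}\label{rprime}
r'\le c\lambda r\qquad\text{and}\qquad r'\le c\lambda^{(2+\alpha)/\alpha}r .
\end{equation}
For a bounded function $\rho$ with compact support in a $k$-plane, let
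\[
O(\rho,t)=\int\osc\big(\rho,B(w,3\sqrt k\,t)\big)\,dw .
\]

\begin{lemma}\label{image}
Let $(S^i)$ be matched at level $Z$, and let $b$ be allowed. Let $E'$ be the image under $Dg$ of the tangent plane at the centre of $S^1$. Then each $gS^i$ is the graph of a function $\tilde h^i$ over a compact set $U^i\subset E'$, and $g_*S^i$ projects to a density $\rho^i$ on $U^i$. Moreover:
\begin{enumerate}
\item the graph of $\tilde h^i$ over any cube in $U^i$ of side at most $r'$ is a plaque, and all the $U^i$ contain a common cube of side $r'$ centred under the image of the centre of $S^1$;
\item $|\tilde h^i-\tilde h^1|\le C\lambda^{-1}\zeta r$ on $U^i\cap U^1$;
\item $\int\min_i\rho^i\ge1-C_N\zeta^{\alpha/2}$;
\item $O(\rho^i,t)\le C(t/r')^\alpha$ for $t\le r'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Comparing derivatives with difference quotients at scale $r\sqrt\zeta/2$ gives
\begin{equation}\label{interp}
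\|Dh^i-Dh^1\|\le C\zeta^{\alpha/2}.
\end{equation}
So the whole family has small diameter in $\G$, and $\fm_N\ge\lambda/2$ and $\fc_N\le2/\lambda$ at all its points.

Let $G$ be the nearest point projection onto $M$ followed by $g$. Let $\Psi^i=G\circ\iota^i$, and let $\Theta^i$ be $\Psi^i$ followed by the orthogonal projection onto $E'$. Then
\begin{equation}\label{Psi}
[D\Psi^i]_\alpha\le C_N\eps r^{-\alpha},\qquad|\Psi^i-\Psi^1|\le C_N\zeta r,\qquad\|D\Psi^i-D\Psi^1\|\le C_N\zeta^{\alpha/2}.
\end{equation}
Let $A:E\to E'$ be $D\Psi^1$ at the centre of $Q$. We have $\|A^{-1}\|\le2/\lambda$, and \eqref{Psi} gives $\|A^{-1}D\Theta^i-I\|\le1/2$. Hence $\Theta^i$ is injective, and its inverse is $(4/\lambda)$-Lipschitz on $U^i=\Theta^i(Q)$. It follows that
\begin{equation}\label{ball}
U^i\supset B\big(\Theta^i(u),\tfrac\lambda4\dist(u,\partial Q)\big)\qquad\text{for all }u\in Q .
\end{equation}
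By \eqref{Psi} again, $gS^i$ is a graph over $U^i$ with $\|D\tilde h^i\|\le1$.

For $w=\Theta^i(u)$, let $\Pi$ be the projection onto $E'^\perp$ along the tangent plane of $gS^i$ over $w$. It has norm at most $2$. Since $DG$ vanishes on the normal space of $M$, the bound on $\fc_N$ gives
\begin{equation}\label{Pi}
\Pi\,D\Psi^i(u)=0,\qquad\|\Pi\,DG(\iota^i(u))\|\le4/\lambda .
\end{equation}

(1) Drop the index $i$, and let $w'=\Theta(u')$. Then
\begin{align*}
D\tilde h(w')-D\tilde h(w)&=\Pi\big(D\Psi(u')-D\Psi(u)\big)D\Theta(u')^{-1},\\
D\Psi(u')-D\Psi(u)&=DG(\iota u)\big(D\iota(u')-D\iota(u)\big)+\big(DG(\iota u')-DG(\iota u)\big)D\iota(u').
\end{align*}
As $r_*$ is small, \eqref{Pi} yields
\[
[D\tilde h]_\alpha\le C(\lambda^{-1}\eps r^{-\alpha}+C_N)\lambda^{-1-\alpha}\le C\lambda^{-2-\alpha}\eps r^{-\alpha}.
\]
By \eqref{rprime} this is at most $\eps r'^{-\alpha}$ when $c$ is small. The common cube exists by \eqref{rprime}, \eqref{Psi} and \eqref{ball}.

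(2) If $w=\Theta^1(u)=\Theta^i(u')$, then $|u-u'|\le C_N\zeta r$. By Taylor's formula,
\begin{align*}
\tilde h^i(w)-\tilde h^1(w)&=\Psi^i(u')-\Psi^1(u)\\
&=DG(\iota^1u)\big(h^i(u')-h^1(u')\big)+D\Psi^1(u)(u'-u)+e,
\end{align*}
where $|e|\le C_N\zeta^{1+\alpha}r$. The left side lies in $E'^\perp$, so it is fixed by the projection $\Pi$ associated with $S^1$ and $w$. Now apply \eqref{Pi}, and use that $\zeta_*$ is small.

(3) We have $\rho^i\circ\Theta^i=r^{-k}|\det D\Theta^i|^{-1}$. If $\dist(u,\partial Q)\ge C_N\zeta r$, then $w=\Theta^1(u)$ lies in $U^i$, by \eqref{ball}. With $u'$ as above, \eqref{Psi} gives $|\rho^i(w)/\rho^1(w)-1|\le C_N\zeta^{\alpha/2}$. The other points $u$ fill a fraction at most $C_N\zeta$ of $Q$.

(4) By \eqref{Psi} and the choice of $\eps$,
\[
|\log\rho^i(w)-\log\rho^i(w')|\le(|u-u'|/r)^\alpha\le C\big(|w-w'|/\lambda r\big)^\alpha\qquad\text{on }U^i .
\]
So the balls that do not meet $\partial U^i$ contribute at most $C(t/\lambda r)^\alpha$ to $O(\rho^i,t)$. The centres of the other balls are mapped by $A^{-1}$ into the $(Ct/\lambda)$-neighbourhood of $A^{-1}\Theta^i(\partial Q)$. This set is a $2$-Lipschitz image of $\partial Q$, so the neighbourhood has volume at most $Cr^{k-1}t/\lambda$. Since $\rho^i\le Cr^{-k}|\det A|^{-1}$, these balls contribute at most $Ct/\lambda r$. We conclude by \eqref{rprime}.
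\end{proof}

\subsection{Random cutting}
We keep all densities uniform, at the price of sometimes producing small plaques. The cube with the same centre as $Q$ and three times its side is denoted by $3Q$.

\begin{lemma}\label{cut}
Let $\rho\ge0$ be bounded with compact support, and assume that $O(\rho,t)\to0$ as $t\to0$. Fix a dyadic grid with sides $t=2^{-j}t_0$, $j\ge0$. Then $\rho=\sum_Qc_Q1_Q$ almost everywhere, where $c_Q\ge0$ and $\inf_{3Q}\rho>0$ whenever $c_Q>0$. For each such $t$, the cubes of side less than $t$ carry mass at most $O(\rho,t)$.
\end{lemma}

\begin{proof}
Let $\rho_t$ equal $\inf_{3Q}\rho$ on each cube $Q$ of side $t$. Then $\rho_t\le\rho_{t/2}\le\rho$ and $\int(\rho-\rho_t)\le O(\rho,t)$. Write $\rho=\rho_{t_0}+\sum_t(\rho_{t/2}-\rho_t)$.
\end{proof}

Put $r_1=\frac12r_*e^{-\gamma-KN}$, and write $x_+=\max\{x,0\}$.

\begin{lemma}\label{step}
Let $(S^i)$ be matched at level $Z$, with depth $W$, and let $b$ be allowed. There are countably valued random plaques $\tilde S^i\subset gS^i$ with $\EE\tilde S^i=g_*S^i$, and a random \emph{loss} $a\ge0$ with $\EE e^{\alpha a/4}\le e^{C_0}$, such that:
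\begin{enumerate}
\item $W(\tilde S^i)\le(W-\gamma)_++4\Gamma b+a$;
\item if $\tilde Z=Z+\gamma-5\Gamma b-a$ is nonnegative, then $(\tilde S^i)$ is matched at level $\tilde Z$;
\item if $W(\tilde S^i)<\gamma$, then all points of $g^{-1}\tilde S^i$ have margin at least $r_1$ in $S^i$.
\end{enumerate}
The plaques over the common cube of Lemma~\ref{image}(1) satisfy \textup{(1)} and \textup{(2)} with $a=C_0$.
\end{lemma}

We call the first construction a \emph{random step} and the second a \emph{centred step}. Random steps will always use the least allowed $b$.

\begin{proof}
Let $\rho^0=\min_i\rho^i$. The oscillations of $\rho^0$ and of $\rho^i-\rho^0$ are bounded by sums of oscillations of the $\rho^j$. So these functions also satisfy Lemma~\ref{image}(4). Decompose them by Lemma~\ref{cut}, with $t_0=r'$.

With probability $\int\rho^0$, choose one cube from the decomposition of $\rho^0$, with probability proportional to its mass, and use it for every $i$. Otherwise we say that the family \emph{splits}, and for each $i$ we choose a cube from the decomposition of $\rho^i-\rho^0$ in the same way. Let $\tilde S^i$ be the graph of $\tilde h^i$ over its cube. Then $\EE\tilde S^i=g_*S^i$. If $\tilde S^i$ has size $r'e^{-a^i}$, then $\PP(a^i>t)\le Ce^{-\alpha t}$.

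For a large constant $C$, set
\[
a=C+\max\big\{\max\nolimits_ia^i,\ (Z+\gamma)1_{\rm split}\big\}.
\]
By Lemma~\ref{image}(3), and because $\zeta_*$ is small,
\[
\PP\big((Z+\gamma)1_{\rm split}>t\big)\le C_N\zeta_*^{\alpha/2}e^{-\alpha Z/2}\,1_{t<Z+\gamma}\le e^{-\alpha t/2}.
\]
So $\EE e^{\alpha a/4}$ is bounded by a constant that does not depend on $N$.

Item (1) follows from the definition of $r'$ and from $\gamma\le\Gamma$. If the family splits, then $\tilde Z<0$. If it does not, Lemma~\ref{image}(2) shows that the ratio of distance to size is at most $C\zeta e^{a^1-\gamma}$ for $b=0$, and at most $C\zeta e^{a^1+4\Gamma}$ for $b=1$. This gives (2). The same computation with $a^i=0$ treats the centred step.

Finally, the chosen cube $Q'$ satisfies $3Q'\subset U^i$, so its points are at distance at least its side from $\Theta^i(\partial Q)$. As $\Theta^i$ is $2e^{KN}$-Lipschitz, (3) follows.
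\end{proof}

We record two facts for later use. First, if $W_{t+1}\le(W_t-\gamma)_++y_t$ for $0\le t<m$, then
\begin{equation}\label{lindley}
W_m\le\max\Big\{W_0+\sum_{t=0}^{m-1}(y_t-\gamma),\ \ \gamma+\max_{1\le j\le m}\sum_{t=m-j}^{m-1}(y_t-\gamma)\Big\}.
\end{equation}
To see this, consider the last $t<m$ with $W_t<\gamma$, if there is one.

Second, call a \emph{move} any replacement of a plaque $S$ by a countably valued random plaque $\tilde S$, at a possibly random time $t\ge0$ later, such that $g^{-t}\tilde S\subset S$ and $\EE\,g^{-t}_*\tilde S=S$. Random steps are moves, and so are compositions of a bounded number of moves. For every move and every Borel set $B\subset\G$, Markov's inequality gives
\begin{equation}\label{pull}
\PP\big(g^{-t}\tilde S\subset B\big)\le S(B).
\end{equation}
The orbit of any point of $g^{-t}\tilde S$ passes through all the intermediate plaques. A process of moves started from given plaques lives on a countable tree, so the choices made in it raise no question of measurability.

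\subsection{Flat plaques}
Put $Z_0=12/\alpha$. A plaque of size $s$ is \emph{flat} if $\|Dh\|\le3/4$ and $[Dh]_\alpha\le s^{-\alpha/2}$.

\begin{lemma}\label{align}
There is $s_0>0$ with the following property. Let $R$ be a flat plaque of size $s\le s_0$. Let $S$ be a plaque with a point $y$ of margin at least $r_1$ that lies within distance $s^2$ of $R$ in $\G$. Then $S$ contains a plaque $\tilde S$ such that $(R,\tilde S)$ is matched at level $Z_0$.
\end{lemma}

\begin{proof}
The tangent planes of $S$ are within $C\eps$ of the one at $y$. So, near $y$, the plaque $S$ is a graph of slope at most $1$ over a ball of radius $r_1/C$ in the plane of $R$. Its derivative has H\"older constant at most $Cr_1^{-\alpha}$. For small $s$ this ball contains the cube of $R$, and the graph over that cube is a plaque. By Taylor's formula, its distance from $R$ is at most $C(s^2+r_1^{-\alpha}s^{1+\alpha}+s^{1+\alpha/2})=o(s)$.
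\end{proof}

We now relate plaques to $\mu$. Fix finitely many $k$-planes, each with an orthonormal basis, such that every $k$-plane has slope less than $1/2$ over one of them. Take a measurable partition subordinate to the unstable manifolds and refine it by a countable partition. We may then assume that each atom lies in an open piece of unstable manifold that is a $C^{1+\alpha}$ graph, of slope at most $3/4$, over a subset of one of these planes.

For $s=2^{-j}$, cut each atom further by the dyadic cubes of side $s$ of its plane. Let $\mu^s_z$ be the conditional measure of $\mu$ on the new atom of $z$, and let $R_s(z)$ be the graph over the corresponding cube. For almost every $z$, the graph $R_s(z)$ is defined and is a flat plaque for all small $s$. We write $\|\cdot\|$ for the distance between measures given by the supremum over Borel sets. The SRB property and Lebesgue's differentiation theorem give
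\begin{equation}\label{srb}
\|\mu^s_z-R_s(z)\|\to0\quad\text{as }s\to0,\qquad\text{for $\mu$-almost every }z .
\end{equation}
Let $A_s$ be the set of $z$ such that $R_s(z)$ is a flat plaque, $\|\mu_z^s-R_s(z)\|\le1/20$ and $\mu^s_z(T^+)\ge19/20$. By \eqref{srb} and martingale convergence, almost every $z\in T^+$ belongs to $A_s$ for all small $s$. For $z\in A_s$ we have $R_s(z)(T^+)\ge9/10$.

\section{Decay of correlations}

In this section we prove Theorem~\ref{main} and Corollary~\ref{ld}. Constants $C,c>0$ may now depend on everything except $\omega$, $n$, $\eta$, the plaques and the observables.

\subsection{Local coupling}
A \emph{matched phase} starts from a family matched at level $Z_0$. It applies random steps, updating the level as in Lemma~\ref{step}(2), and it ends when the level becomes negative.

\begin{lemma}\label{local}
Assume that the first plaque of the family satisfies $S^1(T^+)\ge9/10$. Then, for every $m$, with probability at least $17/20$ the phase makes $m$ steps and its level is then at least $\gamma m/2$.
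\end{lemma}

\begin{proof}
Stop at time $m$ or at the end of the phase, whichever comes first, and call this time $\tau$. By \eqref{pull}, with probability at least $9/10$ the orbit of some point of $T^+$ passes through all the successive first plaques. In that case $5\Gamma\sum_{t<\tau}b_t\le5\Gamma\theta\tau=\gamma\tau/4$.

The sequence $\exp(\frac\alpha4\sum_{t<j}a_t-C_0j)$ is a supermartingale. By Doob's inequality and \eqref{N}, with probability at least $1-e^{-3}>19/20$ we have $\sum_{t<j}a_t\le Z_0+\gamma j/4$ for all $j\le\tau$. On both events the level at time $\tau$ is at least $\gamma\tau/2$, and so $\tau=m$.
\end{proof}

\subsection{The finite decomposition}

\begin{proposition}\label{finite}
There are $q$ and families $\mu^i_\omega$, decomposing $\mu_\omega$ as in Theorem~\ref{main}, which define an ergodic hyperbolic SRB measure over the base $\Omega\times\{1,\dots,q\}$ whose relative square is ergodic. Moreover, $q=1$ if and only if the relative square of $\mu$ is ergodic.
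\end{proposition}

\begin{proof}
We use Hopf's argument. Choose $s$ with $\mu(A_s)>0$. By the Arzel\`a--Ascoli theorem, $A_s$ has a subset $A$ of positive measure such that $(R_s(z),R_s(z'))$ is matched at level $Z_0$ for all $z,z'\in A$. We claim that every invariant set $B$ of the relative square satisfies
\begin{equation}\label{hopf}
1_B(\omega,x,y)=1_B(\omega,x',y)\quad\text{for almost all $\omega$, $y$ and $x,x'\in A_\omega$}.
\end{equation}

Let $\Phi(\omega,x,y)\in[0,1]$ be measurable and uniformly Lipschitz in $x$. Its forward and backward Birkhoff averages $\Phi^+$ and $\Phi^-$ agree almost everywhere. For fixed $\omega$ and $y$, the function $\Phi^-$ is constant on each unstable manifold. Put $\varphi_j=\Phi(\sigma^j\omega,\cdot\,,f^j_\omega y)$. Then, for almost all $z=(\omega,x)$ and $y$,
\[
\frac1n\sum_{j<n}\mu^s_z(\varphi_j\circ f^j_\omega)\to\Phi^-(\omega,x,y).
\]
If $z$ and $z'=(\omega,x')$ belong to $A$, Lemma~\ref{local} gives
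\[
\limsup_j\big|R_s(z)(\varphi_j\circ f^j_\omega)-R_s(z')(\varphi_j\circ f^j_\omega)\big|\le3/20 .
\]
By the definition of $A_s$, it follows that $|\Phi^-(\omega,x,y)-\Phi^-(\omega,x',y)|\le1/4$. Now let $\Phi\to1_B$ in $L^1$. Then $\Phi^-\to1_B$ in $L^1$, and \eqref{hopf} follows.

Take a countable dense family $(B_j)$ of invariant sets. In the fibre over $\omega$, declare $x\sim x'$ if $1_{B_j}(\omega,x,\cdot)=1_{B_j}(\omega,x',\cdot)$ holds $\mu_\omega$-almost everywhere for every $j$. This is a measurable and invariant equivalence relation. The $\mu_\omega$-measure of the class of $x$ is an invariant function, and it is positive on $A$ by \eqref{hopf}. By ergodicity it is a constant $1/q$. Enumerate the classes measurably, and let $\mu^i_\omega$ be the normalised restrictions of $\mu_\omega$ to them. The resulting system over $\Omega\times\{1,\dots,q\}$ is isomorphic to $(F,\mu)$. It is SRB because $\mu^i_\omega\le q\mu_\omega$.

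Its relative square is the normalised restriction of that of $\mu$ to $\{x\sim y\}$. Let $B$ be an invariant subset of this set. By the definition of $\sim$, the function $1_B$ depends on $x$ only through its class. Exchanging the variables, the same is true for $y$. So $1_B$ is an invariant function on the ergodic base $\Omega\times\{1,\dots,q\}$, and it is constant. Conversely, if the relative square of $\mu$ is ergodic, then all the $B_j$ are trivial and $q=1$.
\end{proof}

Until the end of the proof of Theorem~\ref{main} we replace $\Omega$ by this extension. Thus \emph{we assume that the relative square of $\mu$ is ergodic}.

By \cite[Proposition~6.2]{Fu}, the fibrewise correlations of bounded observables then tend to zero in $L^2(P)$, in the Ces\`aro sense. This remains true along multiples of $N$, and it passes to products of observables on the relative square. Hence the invariant sets of the $N$th iterate of the relative square come from $\sigma^N$-invariant sets. So that iterate is ergodic over each of the finitely many ergodic components of $\sigma^N$.

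\subsection{Bringing two plaques together}
Fix $s_1\le s_0$ so small that every point of $\G$ is the centre of a flat plaque of size $s_1$. Partition $\G$ into finitely many Borel \emph{cells} of diameter at most $s_1^2$. A cell is \emph{active} at $\omega$ if its intersection with $T^+$ has positive $\mu_\omega$-measure. A plaque is \emph{ready} if it has a point of margin at least $r_1$ in an active cell.

\begin{lemma}\label{meet}
There are $p\in(0,1)$, constants $C_1$ and $L_*$, and a set $\Omega_*$ filling more than $99/100$ of each ergodic component of $\sigma^N$, with the following property. Let $\omega\in\Omega_*$, and let $S,S'$ be ready at $\omega$. Then there is a family $(R,\tilde S,\tilde S')$ at some time $1\le L\le L_*$, matched at level $Z_0$ and of depth at most $C_1$, such that $R(T^+)\ge9/10$ and
\[
S=p\,g^{-L}_*\tilde S+(1-p)\,\EE S^\flat .
\]
Here $S^\flat\subset S$ is a countably valued random plaque with $\PP(W(S^\flat)>C_1+t)\le e^{-\alpha t}$ for all $t\ge0$. The same holds for $S'$ and $\tilde S'$.
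\end{lemma}

\begin{proof}
By Lemma~\ref{count}(2), there is $s\le s_0$ such that $A_s\cap T^-$ has positive measure over each component of $\sigma^N$. Let $\mathcal T$ be the set of pairs of points of $A_s\cap T^-$ that lie in the same fibre and within distance $s^2/3$ of each other in $\G$. It has positive measure in the relative square over each component. So almost every pair $(z,z')$ has $(z_L,z'_L)\in\mathcal T$ for infinitely many $L$.

Let $L_0$ be large, depending on $s$ and $s_1$. For almost every $\omega$ and any two active cells, there is a least $L\ge L_0$ such that $(z_L,z_L')\in\mathcal T$ for a set of positive measure of pairs $z,z'\in T^+$ taken from these two cells. Let $\Omega_*$ be the set where all these finitely many times are at most $L_*$. It is as large as required when $L_*$ is large.

Let $S,S'$ be ready, and choose such $z$, $z'$ and $L$ for their cells. Let $R_0$ be a flat plaque of size $s_1$ with centre $z$. By Lemma~\ref{align}, $S$ contains a plaque $S_0$ matched with $R_0$ at level $Z_0$. Apply centred steps, with $b=\bb(z_t)$ at time $t$. We get pairs $(R_t,S_t)$ such that $R_t$ has centre $z_t$ and $S_t\subset g^tS$.

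Because $z\in T^+$ and $C_0\le\gamma/4$, the level at time $t$ is at least $\gamma t/2$, so the construction never stops. Because $z_L\in T^-$, the numbers $y_t=4\Gamma\bb(z_t)+C_0$ have average at most $\gamma/2$ on every final segment of $[0,L)$. By \eqref{lindley}, $W(S_L)\le\gamma$ if $L_0$ is large. So the centre of $S_L$ has margin at least $r_1$. By \eqref{interp}, it lies within $s^2/3$ of $z_L$ if $L_0$ is large.

In the same way, $g^LS'$ contains a plaque whose centre has margin at least $r_1$ and lies within $s^2/3$ of $z'_L$. Put $R=R_s(z_L)$. Lemma~\ref{align} now gives $\tilde S\subset g^LS$ and $\tilde S'\subset g^LS'$, both matched with $R$ at level $Z_0$.

Let $Q$ be the cube of $S$, of side $r\ge2r_1$. In the coordinates of the two cubes, $g^{-L}:\tilde S\to S$ is a bi-Lipschitz $C^{1+\alpha}$ embedding of a cube of side $s$ into $Q$. Its constants depend only on $L_*$, $N$, $M$ and the bounds for the maps. So $g^{-L}_*\tilde S$ has a density $\rho\le C$ on $Q$, and $O(\rho,t)\le Ct^\alpha$ for $t\le r_1$, as in Lemma~\ref{image}(4). For small $p$ the function $(r^{-k}1_Q-p\rho)/(1-p)$ is nonnegative, and it satisfies the same oscillation bound. Lemma~\ref{cut}, with $t_0=r_1$, gives $S^\flat$. Finally take $C_1$ large.
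\end{proof}

\subsection{Loss of memory}
Let $\mathcal N_\omega\subset\G$ be the set of points $z$ such that, for some $t\ge0$, the point $z_t$ belongs to $T^+$ and to a cell that is not active at $\sigma^{tN}\omega$. By equivariance, $\mu_\omega(\mathcal N_\omega)=0$ for almost every $\omega$. In the fibre over $\omega$ put
\[
B_n=\{\HH>nN\}\cup\mathcal N_\omega .
\]

\begin{proposition}\label{memory}
For almost every $\omega$ and all $n\ge n_1(\omega)$, any two plaques $S,S'$ of depth at most $\gamma n/100$ satisfy
\[
|S(\varphi\circ g^n)-S'(\varphi\circ g^n)|\le2\|\varphi\|_\infty\big(S(B_n)+S'(B_n)\big)+Ce^{-c\eta n}\|\varphi\|_\eta .
\]
\end{proposition}

\begin{proof}
By Birkhoff's theorem, for large $n$ at most $n/100$ times $t\in[0,n)$ have $\sigma^{tN}\omega\notin\Omega_*$.

\emph{The coupling.} We evolve the two plaques up to time $n$. Suppose that at time $t$ no matched phase is running.
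\begin{itemize}
\item If $t\le n-L_*$, if $\sigma^{tN}\omega\in\Omega_*$ and if both plaques are ready, we make an \emph{attempt}, using Lemma~\ref{meet}. With probability $p$ we jump to time $t+L$ and start a matched phase with the family $(R,\tilde S,\tilde S')$. The auxiliary plaque $R$ is discarded when the phase ends. With probability $1-p$ we replace the plaques by $S^\flat$ and $S'^\flat$, record the losses $(W(S^\flat)-C_1)_+$ and $(W(S'^\flat)-C_1)_+$, and then apply a random step to each plaque separately.
\item Otherwise $t$ is a \emph{waiting time}, and we apply a random step to each plaque separately.
\end{itemize}
Each of the two plaques undergoes a sequence of moves. So the plaques $S_n,S_n'$ at time $n$ satisfy $\EE S_n=g^n_*S$ and $\EE S_n'=g^n_*S'$.

\emph{Three likely events.} Let $\mathcal A$ be the number of attempts. By Lemma~\ref{local}, each attempt has conditional probability at least $4p/5$ of starting a phase that is still running at time $n$. Hence $\PP(\mathcal A>j)\le(1-4p/5)^j$ for every integer $j\ge0$. Outside an event of probability $Ce^{-cn}$ we therefore have
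\begin{equation}\label{e1}
\mathcal A\,(C_1/\gamma+L_*+1)\le n/100 .
\end{equation}
There are at most $4n$ losses, and each satisfies $\EE e^{\alpha a/4}\le e^{C_0}$ given the past. By \eqref{N}, outside an event of probability $e^{-n}$ their sum satisfies
\begin{equation}\label{e2}
\textstyle\sum a\le\gamma n/100 .
\end{equation}
By \eqref{pull}, outside an event of probability $S(B_n)+S'(B_n)$ there are points $z,z'\notin B_n$ whose orbits pass through all the successive first and second plaques, respectively. In a step applied to a family that contains the first plaque we have $b\le\bb(z_t)$. By Lemma~\ref{count}(1), the sum over these steps satisfies
\begin{equation}\label{e3}
\textstyle5\Gamma\sum b\le5\Gamma\beta n\le\gamma n/1000 .
\end{equation}
The same holds for the second plaque. We now assume all three events and account for the time.

\emph{Small plaques.} By Lemma~\ref{step}(1), a step changes the depth $W$ of the first plaque by at most $-\min\{W,\gamma\}+4\Gamma b+a$. The jump or the recutting in an attempt increases it by at most $C_1$ plus the recorded loss. Depths are nonnegative. So the number of steps that start from depth at least $\gamma$ is at most
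\[
\textstyle\gamma^{-1}\big(W(S)+4\Gamma\sum b+\sum a+C_1\mathcal A\big)\le0.021\,n+C_1\mathcal A/\gamma .
\]
A waiting time is followed by a step, by an attempt, or by time $n$. Hence at most $0.031\,n+1$ waiting times $t$ have $W(S_{t+1})\ge\gamma$.

\emph{Waiting times.} Let $t$ be a waiting time with $W(S_{t+1})<\gamma$ and $z_t\in T^+$. By Lemma~\ref{step}(3), the point $z_t$ has margin at least $r_1$ in $S_t$. Its cell is active because $z\notin\mathcal N_\omega$. So $S_t$ is ready. By Lemma~\ref{count}(1), the first plaque therefore fails to be ready at no more than $0.036\,n+1$ waiting times, and so does the second. For large $n$, the number of waiting times is at most
\[
2(0.036\,n+1)+n/100+L_*\le n/10 .
\]

\emph{Attempts and completed phases.} Attempts use at most $\mathcal AL_*\le n/100$ units of time. A completed phase starts at a positive level and ends at a negative one. So $\gamma$ times its length is less than the sum of $5\Gamma b+a$ over its steps. By \eqref{e2} and \eqref{e3}, the completed phases have total length at most $0.011\,n$.

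All this uses less than $n/4$ units of time. So a phase is running at time $n$, and it has lasted at least $3n/4$ steps. By \eqref{e2} and \eqref{e3} again, its level is at least $\gamma n/2$. Then $S_n$ and $S_n'$ are graphs over the same cube at distance at most $e^{-\gamma n/2}$, and
\[
|S_n(\varphi)-S'_n(\varphi)|\le Ce^{-\eta\gamma n/2}\|\varphi\|_\eta .
\]
On the exceptional events this difference is at most $2\|\varphi\|_\infty$. Taking expectations ends the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Fix a typical $\omega$, an integer $n\ge\max\{n_1(\omega),1000\}$, and $\epsilon>0$. By \eqref{srb}, the number $\int\|\mu^s_z-R_s(z)\|\,d\mu_\omega(z)$ tends to zero with $s$. Here $R_s(z)$ is replaced by a fixed plaque of size $s$ wherever it is not a plaque. By Poincar\'e recurrence, there are $s$ and arbitrarily large $m$ such that $\mu_{\sigma^{-mN}\omega}$ is within distance $\epsilon$ of an average of plaques of size $s$. Take $m$ so large that these plaques have depth at most $\gamma m/4$.

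Let $S$ be one of them, and let $\nu$ be its image at time $0$. Apply $m$ random steps to $S$. By \eqref{pull}, outside an event of probability $\nu(B_n)$ the final plaque contains a point with $\HH\le nN$. In that case Lemma~\ref{count}(1) gives
\[
4\Gamma\sum_{t=-j}^{-1}b_t\le\gamma(j+n)/1000\qquad\text{for all }1\le j\le m .
\]
The probability that $\sum_{t=-j}^{-1}a_t>\gamma j/2+\gamma n/400$ for some $j$ is at most
\[
\sum_{j\ge1}\exp\big(C_0j-\alpha\gamma j/8-\alpha\gamma n/1600\big)\le e^{-n}.
\]
Outside these two events, \eqref{lindley} shows that the final depth is at most $\gamma n/200$. Now bisect the cubes until every depth is at least $\gamma n/200$. We obtain $\nu=\sum_ip_iS_i$, where
\[
W(S_i)\ge\gamma n/200\ \text{ for all }i,\qquad\sum_{W(S_i)>\gamma n/100}p_i\le\nu(B_n)+e^{-n}.
\]

Let $\nu'=\sum_jp_j'S_j'$ come from another plaque in the same way. The oscillation of $\psi$ on each $S_i$ is at most $Ce^{-c\eta n}\|\psi\|_\eta$. So, up to an error $Ce^{-c\eta n}\|\varphi\|_\infty\|\psi\|_\eta$,
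\[
\nu(\psi\cdot\varphi\circ g^n)-\nu(\psi)\,\nu'(\varphi\circ g^n)=\sum_{i,j}p_ip'_j\,S_i(\psi)\big(S_i(\varphi\circ g^n)-S_j'(\varphi\circ g^n)\big).
\]
Apply Proposition~\ref{memory} when both depths are at most $\gamma n/100$, and the trivial bound otherwise. The left side is then bounded in absolute value by
\[
4\|\varphi\|_\infty\|\psi\|_\infty\big(\nu(B_n)+\nu'(B_n)\big)+Ce^{-c\eta n}\|\varphi\|_\eta\|\psi\|_\eta .
\]
Average over two independent choices of the initial plaque. The average of $\nu$ is within $\epsilon$ of $\mu_\omega$, and $\epsilon$ is arbitrary. Hence
\[
|\CC_{nN}(\varphi,\psi,\mu_\omega)|\le8\|\varphi\|_\infty\|\psi\|_\infty\,\mu_\omega\{\HH>nN\}+Ce^{-c\eta n}\|\varphi\|_\eta\|\psi\|_\eta .
\]
For a time $nN+i$ with $0\le i<N$, apply this to $\varphi\circ f^i_{\sigma^{nN}\omega}$, and note that $nN\ge(nN+i)/2$. Together with Proposition~\ref{finite}, this proves the theorem. \qed

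\subsection{Proof of Corollary~\ref{ld}}
Put $\Sigma_j=\lambda_1+\dots+\lambda_j$, with $\Sigma_0=0$. Let $2\chi=\min\{\lambda_k,-\lambda_{k+1}\}$ and $\epsilon=\chi\delta/10$. By the subadditive ergodic theorem, there is $\ell$ such that
\[
\Xi=\sum_{j=k-1}^{k+1}\Big|\frac1\ell\log\|{\wedge^j}Df^\ell_\omega(x)\|-\Sigma_j\Big|
\]
has integral at most $\epsilon$. Let $J_\ell=\frac1\ell\sum_{i<\ell}J\circ F^i$ and $\Delta=\Xi+\Sigma_k-J_\ell$. Since $e^{\ell J_\ell}\le\|{\wedge^k}Df^\ell_\omega\|$, we have $\Delta\ge0$. Also
\[
\fm_\ell\ge e^{\ell J_\ell}/\|{\wedge^{k-1}}Df^\ell_\omega\|\ge e^{\ell(\lambda_k-\Delta)},\qquad
\fc_\ell\le\|{\wedge^{k+1}}Df^\ell_\omega\|/e^{\ell J_\ell}\le e^{\ell(\lambda_{k+1}+\Delta)} .
\]
So $\Delta>\chi$ outside $\Lambda(\ell,\chi)$. As $\int J\,d\mu=\Sigma_k$, we have $\int\Delta\,d\mu\le\epsilon$, and the pair $(\ell,\chi)$ is admissible.

Let $z\notin\mathcal D_n(J,\epsilon)\cup\mathcal D_n(\Xi,\epsilon)$ and $m\ge n$. Then
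\[
\#\{-m\le j<m:F^jz\notin\Lambda(\ell,\chi)\}\le\chi^{-1}\sum_{j=-m}^{m-1}\Delta(F^jz)\le\chi^{-1}(6\epsilon m+C\ell).
\]
For large $n$ this is at most $\delta m$, and so $\HH(z)\le n$. \qed

\section{Absolutely continuous noise}

In this section we prove Theorem~\ref{noise} and Corollary~\ref{henon}. Bounded transition densities make $\nu$ absolutely continuous. By \cite{LY} (see also \cite[Chapters IV and VI]{LQ}), the sample measures of an absolutely continuous stationary measure with a positive exponent have absolutely continuous conditional measures on unstable manifolds. So $\mu$ is an ergodic hyperbolic SRB measure.

Both $\mu_\omega$ and $E^u(\omega,x)$ depend on $\omega$ only through $(\omega_j)_{j<0}$. Hence, under $\mu$, the sequence $x_j=f^j_\omega x$ is a stationary Markov chain, and $(x,E^u)$ is independent of $(\omega_j)_{j\ge0}$. We call a sequence of events \emph{rare} if its $\mu$-measures decay exponentially.

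\subsection{Large deviations for the one-point motion}

\begin{lemma}\label{doeblin}
Let $\Phi$ be bounded and measurable, and let it depend only on $x$ and $\omega_0,\dots,\omega_{\ell-1}$. For every $\epsilon>0$, the events $|\frac1n\sum_{j<n}\Phi\circ F^j-\int\Phi\,d\mu|>\epsilon$ are rare.
\end{lemma}

\begin{proof}
Let $\varphi(x)=\int\Phi(\omega,x)\,dP$. Along each residue class modulo $\ell$, the terms $\Phi\circ F^j-\varphi(x_j)$ are bounded martingale differences. By Azuma's inequality, it suffices to treat $\varphi$.

The transition kernel $\mathcal P$ satisfies Doeblin's condition on an absorbing set of full $\nu$-measure. By \cite[Chapter~V, \S5]{Do}, on the ergodic class that carries $\nu$ its powers converge uniformly and exponentially fast, up to a period. Thus $|\sum_{j<m}\mathcal P^j\varphi-m\nu(\varphi)|\le C$ almost everywhere, for all $m$. Fix $m>2C/\epsilon$, and apply Azuma's inequality to the sums of $\varphi(x_j)$ over consecutive blocks of length $m$.
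\end{proof}

Let $(\phi_n)$ be a subadditive cocycle with $|\phi_n|\le Cn$, where $\phi_n$ depends only on $x$ and $\omega_0,\dots,\omega_{n-1}$. Let $\bar\phi=\lim\frac1n\int\phi_n\,d\mu$. For each $\ell$ we have $\phi_n\le\frac1\ell\sum_{j<n}\phi_\ell\circ F^j+C\ell$. Taking $\ell$ large, Lemma~\ref{doeblin} shows that
\begin{equation}\label{upper}
\text{the events }\ \phi_n>n(\bar\phi+\epsilon)\ \text{ are rare, for every }\epsilon>0 .
\end{equation}

\subsection{The unstable Jacobian}
Lemma~\ref{doeblin} does not apply to $J$, which depends on the whole past. The derivative cocycle may also have invariant subbundles, so we cannot expect estimates that are uniform over all planes.

\begin{lemma}\label{jac}
For every $\epsilon>0$, the events $|\frac1n\sum_{j<n}J\circ F^j-\Sigma_k|>\epsilon$ are rare.
\end{lemma}

\begin{proof}
Let $A^n=\wedge^kDf^n_\omega(x)$, whose top exponent is $\Sigma_k$. Let $e(z)$ be a unit vector spanning $\wedge^kE^u(z)$. Then $\sum_{j<n}J\circ F^j=\log|A^ne|$, and the upper deviations are covered by \eqref{upper}.

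We use Kifer's nonrandom filtration \cite[Theorem~III.1.2]{Ki}. It gives a measurable subbundle $V_x\subset\wedge^kT_xM$, possibly zero, which does not depend on $\omega$ and is almost surely invariant, with two properties. The restriction $A_V$ of $A$ to $V$ has top exponent $\Sigma'<\Sigma_k$. For $\nu$-almost every $x$ and every $v\notin V_x$, almost surely $\frac1n\log|A^nv|\to\Sigma_k$. With respect to $V\oplus V^\perp$, write
\[
A=\begin{pmatrix}A_V&B\\0&\bar A\end{pmatrix},\qquad e=e_V+\bar e .
\]
Since $e$ grows at rate $\Sigma_k$, we have $\bar e\ne0$ almost surely.

\emph{Growth in the quotient.} For a block triangular cocycle, the exponent of $v\in V^\perp$ under $A$ is at most the maximum of $\Sigma'$ and its exponent under $\bar A$. So, for almost every $x$, each nonzero $v\in V_x^\perp$ almost surely has exponent $\Sigma_k$ under $\bar A$. Put
\[
u_m(x)=\inf_{v\in V_x^\perp,\,|v|=1}\int\log|\bar A^mv|\,dP .
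\]
Let $v_m\to v$ be unit vectors. Almost surely $v$ lies outside the slow Oseledets space of $\bar A$, and the convergence of $\frac1m\log|\bar A^m\cdot|$ to $\Sigma_k$ is uniform near such a vector. By bounded convergence and compactness of the sphere, $u_m(x)/m\to\Sigma_k$ for almost every $x$. So we can fix $m$ with $\int u_m\,d\nu\ge m(\Sigma_k-\epsilon)$.

The variables $Y_j=\log(|\bar A^{j+m}\bar e|/|\bar A^j\bar e|)$ are bounded. Given $x$ and $(\omega_i)_{i<j}$, the expectation of $Y_j$ is at least $u_m(x_j)$. Moreover, $\sum_{j<n}Y_j$ differs from $m\log(|\bar A^n\bar e|/|\bar e|)$ by a bounded quantity. Apply Azuma's inequality in each residue class modulo $m$, and Lemma~\ref{doeblin} to $u_m$. Since $\epsilon$ is arbitrary, we find that
\begin{equation}\label{quot}
\text{the events }\ |\bar A^n\bar e|<e^{n(\Sigma_k-\epsilon)}|\bar e|\ \text{ are rare, for every }\epsilon>0 .
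\end{equation}
If $V=0$, this ends the proof.

\emph{The angle with $V$.} Let $\tau=|e_V|/|\bar e|$, and let $\rho_j(z)$ be the value of $\|A_V^j\|\,|\bar e|/|\bar A^j\bar e|$ at the point $F^{-j}z$. The line spanned by $e$ is equivariant. Iterating the triangular form therefore gives
\[
\tau(z)\le\rho_m(z)\,\tau(F^{-m}z)+C\sum_{j<m}\rho_j(z)\qquad\text{for all }m\ge1 .
\]
By \eqref{upper} for $\log\|A_V^n\|$, by \eqref{quot} and by the invariance of $\mu$, there is $c>0$ such that the events $\rho_j>e^{-cj}$ are rare. So the first term on the right tends to zero in probability, and $\tau\le C\sum_j\rho_j$ almost surely.

We always have $\rho_j\le e^{2kKj}$. If $\rho_j\le e^{-cj}$ for all $j\ge n$, then $\tau\le Ce^{2kKn}$. Hence $\log(1+\tau)$ has an exponential tail, and the events $|\bar e|=(1+\tau^2)^{-1/2}<e^{-\epsilon n}$ are rare. Since $|A^ne|\ge|\bar A^n\bar e|$, the lemma follows from \eqref{quot}.
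\end{proof}

\subsection{Proofs of Theorem~\ref{noise} and Corollary~\ref{henon}}
Take $\epsilon$ and $\Xi$ from Corollary~\ref{ld}. Apply Lemma~\ref{doeblin} to $\Xi$ and Lemma~\ref{jac} to $J$. Using the invariance of $\mu$ and summing over $m\ge n$, we get
\[
\mu\big(\mathcal D_n(J,\epsilon)\cup\mathcal D_n(\Xi,\epsilon)\big)\le Ce^{-cn}.
\]
By Markov's inequality and the Borel--Cantelli lemma, for almost every $\omega$ the $\mu_\omega$-measure of this set is at most $e^{-cn/2}$ for all large $n$. Since $\mu^i_\omega\le q\mu_\omega$, Corollary~\ref{ld} gives the estimate of Theorem~\ref{noise} for large $n$. The remaining values of $n$ are absorbed in $C_\omega$. This proves Theorem~\ref{noise}.

For the H\'enon maps, the map $(t_0,t_1)\mapsto f_{t_1}\circ f_{t_0}(x,y)$ is injective and its Jacobian has modulus $|b|$. So the two-step transition densities are bounded. Also $\lambda_1+\lambda_2=\log|b|\le0$, and hence $\lambda_2<0$. Finally, restrict $f_0$ to a large disc containing the support of the stationary measure, and extend it to a smooth diffeomorphism of the sphere. Compose this extension with the flow of a smooth vector field that equals $\partial_x$ on a sufficiently large disc. This gives diffeomorphisms of the sphere that agree with the $f_t$ near the support, and Theorem~\ref{noise} applies. \qed

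\end{document}
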